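\documentclass[conference]{IEEEtran}

\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\code}{\mathcal{C}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mi}{M_{\mathrm{in}}}
\newcommand{\Mo}{M_{\mathrm{out}}}

\title{Robust Decoding of Constant-Rate Reed--Muller Codes
Is Hard under Low-Noise LPN}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Assuming that learning parity with low noise (LPN) requires more than
quasi-polynomial time, we prove that there are pseudorandom words within
distance $o(N)$ of every constant-rate Reed--Muller code of length $N$.
Consequently, flipping a vanishing fraction of the transmitted bits,
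independently of the message, defeats every efficient decoder on every
symmetric channel. Bit-MAP decoding still achieves capacity, but no
quasi-polynomial-time decoder improves on the uncoded bit error
probability. The proof rests on four facts: (i) a function that satisfies
certain parity checks can be interpolated at a given degree on more points
than a Hamming ball contains, (ii) by routing in the hypercube, these
checks can be made to describe an LPN code, (iii) the resulting gain in
degree adds up under tensor products, and (iv) LPN lets us form such
products pseudorandomly. The binary symmetric channel without the
additional flips remains open.
\end{abstract}

\begin{IEEEkeywords}
RM codes, MAP decoding, decoding complexity, LPN, natural proofs
\end{IEEEkeywords}

%----------------------------------------------------
\section{Introduction} \label{sec:intro}
%----------------------------------------------------

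The performance of Reed--Muller (RM) codes \cite{Mul54,Ree54} under
maximum a posteriori (MAP) decoding is by now well understood to first
order. Kudekar, Mondelli, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KMSU15},
and independently Kumar and Pfister \cite{KuP15}, proved that they achieve
capacity on the binary erasure channel (BEC). Reeves and Pfister
\cite{ReP24} extended this to all binary memoryless symmetric (BMS)
channels, and Abbe and Sandon \cite{AbS23} passed from bit error to block
error. The question that \cite{KMSU15} singled out as the most important
one in practice is whether MAP performance can be had at low complexity.
Once the channel makes errors, little is known. The algorithm of
Saptharishi, Shpilka and Volk \cite{SSV17} corrects a constant fraction of
random errors for codes of length $2^n$ and order $o(\sqrt n)$, whose rate
vanishes. At constant rate no polynomial-time decoder is known
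\cite{ASS26}. On the negative side, polynomial reconstruction is NP-hard
when the evaluation points are part of the input \cite{GKS10}, and a link
between RM decoding and noisy parity problems has been used to show that
some of the latter are easy \cite{BLRS26}. We know of no earlier result
that, under a standard assumption, excludes even a rough decoder for RM
codes of constant rate.

We answer the question in the negative for all decoders that tolerate a
vanishing fraction of additional bit flips. The MAP decoder tolerates such
flips at every rate below capacity. Under the low-noise LPN assumption, no
efficient decoder tolerates them at any rate $R\in(0,1)$ on any BMS
channel. In fact, no efficient algorithm can tell the perturbed codeword
from a uniformly random string. Our proof needs the additional flips, so it
does not settle the case of the plain binary symmetric channel (BSC).

%----------------------------------------------------
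\section{Main Result} \label{sec:main}
%----------------------------------------------------

We view a word of length $N=2^n$ as a function $\{0,1\}^n\to\F_2$. The code
RM$(n,r)$ consists of the polynomials of degree at most $r$. We write $|x|$
for the Hamming weight and $z\prec x$ if $z_i\le x_i$ for all $i$. The
monomial $\chi_z(x)=\prod_{i:z_i=1}x_i$ equals $1$ exactly when $z\prec x$.
Logarithms are to base $2$, and $h_2$ is the binary entropy function.

A BMS channel $W$ has a finite output alphabet $\mathcal Y$ with an
involution $\sigma$ such that $W(y|1)=W(\sigma(y)|0)$. Its \emph{uncoded
error probability} is
\[
p_W=\tfrac12\sum_y\min\{W(y|0),W(y|1)\}.
\]
This is $p$ for the BSC$(p)$ and $\epsilon/2$ for the BEC$(\epsilon)$. The
bit error probability of a decoder is averaged over the $N$ positions.

An algorithm is \emph{efficient} if it is a family of Boolean circuits of
size at most $2^{n^\beta}$ for some constant $\beta$. This includes all
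algorithms that run in time polynomial in $N$. A random word is
\emph{pseudorandom} if, for every $\beta$ and all large $n$, no circuit of
size $2^{n^\beta}$ distinguishes it from a uniform word with advantage
$2^{-n^\beta}$. Since circuits are non-uniform, we may let them use
auxiliary randomness with any distribution, which can be fixed by
averaging.

\begin{definition}[Low-Noise LPN]\label{def:lpn}
Let $0<\delta<1$. Let $A\in\F_2^{q\times k}$, $s\in\F_2^k$ and
$u\in\F_2^q$ be uniform, and let $e\in\F_2^q$ have i.i.d.\
Bernoulli$(k^{-\delta})$ entries, all independent. The assumption
LPN$(\delta)$ states the following. For every constant $\beta$, all large
$k$, and all $q\le Q=2^{(\log k)^\beta}$, no circuit of size $Q$
distinguishes $(A,As+e)$ from $(A,u)$ with advantage $1/Q$.
\end{definition}

This is the problem of decoding a random linear code \cite{BFKL93,Ale03};
see \cite{AGNTV26} for recent evidence of its hardness for every
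$\delta<1$. The best known attacks take time $\exp(k^{1-\delta-o(1)})$, far
more than the assumption excludes.

\begin{theorem}[Robust Decoding of RM Codes Is Hard]\label{the:main}
There are constants $\delta<1$ and $c>0$ for which LPN$(\delta)$ implies
the following. Let the rates of the codes RM$(n,r_n)$ converge to
$R\in(0,1)$. Then there are random words $Z=Z_n$ of weight at most
$2^{-n^c}N$ with the property below. Let $X$ be a uniform codeword
independent of $Z$, and send $X+Z$ over any BMS channel $W$ of capacity
$C>R$. Then, as $n\to\infty$:
\begin{itemize}
\item[(i)] the bit error probability of the bit-MAP decoder for $X$ tends
to $0$;
\item[(ii)] the bit error probability of every efficient decoder is at
least $p_W-o(1)$;
\item[(iii)] if $\rho<1/2$ and $h_2(\rho)<1-R$, then every efficient
decoder that outputs a codeword lands within distance $\rho N$ of $X$ with
probability $o(1)$.
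\end{itemize}
\end{theorem}

Part (i) needs no assumption and holds for every $Z$ of weight $o(N)$.
Parts (ii) and (iii) follow from the next statement, which also covers
codes of vanishing rate.

\begin{theorem}[Pseudorandom Words Near RM Codes]\label{the:prf}
For every $\gamma>0$ there are $\delta<1$ and $c>0$ for which LPN$(\delta)$
implies the following. There is a pseudorandom word $F$ of length $N=2^n$
that, for all large $n$, always lies within distance $2^{-n^c}N$ of
RM$(n,\lfloor n/2-n^{1-\gamma}\rfloor)$.
\end{theorem}

Here is the plan. Any function agrees with a polynomial of degree $r$ on
the points of weight at most $r$. Since the weight concentrates around
$n/2$, any function is close to a polynomial of degree slightly above
$n/2$. We will replace the weight by a \emph{height} whose mean is smaller.
This is possible only for functions that satisfy some parity checks. On a
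small group of variables, we arrange that these checks describe an LPN
code, so that very little noise hides them. The mean height of one group
drops only slightly. Over many groups, however, the drops add up linearly,
while the fluctuations grow like a square root.

\begin{definition}[Adapted Functions]\label{def:adapted}
A \emph{height} is a map $\phi:\{0,1\}^j\to\{0,1,2,\dots\}$. A function
$g:\{0,1\}^j\to\F_2$ is \emph{$\phi$-adapted} if, for every $i\ge0$, it
agrees on $\{x:\phi(x)\le i\}$ with some polynomial of degree at most $i$.
\end{definition}

The $\phi$-adapted functions form a linear space. For any set $U$ of
points, the matrix $(\chi_z(x))_{x,z\in U}$ is unitriangular when the
points are ordered by weight. So every function on $U$ is interpolated by a
unique combination of the monomials $\chi_z$ with $z\in U$. In particular,
every function is adapted to the Hamming weight.

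\begin{lemma}[Heights Add]\label{lem:add}
If $g$ is $\phi$-adapted and $g'$ is $\phi'$-adapted, then $g(x)g'(x')$ is
adapted to $\phi(x)+\phi'(x')$.
\end{lemma}
\begin{IEEEproof}
Let $P_i$ have degree at most $i$ and agree with $g$ on $\{\phi\le i\}$.
Put $P_{-1}=0$ and $g_i=P_i-P_{i-1}$. Then $g_i$ has degree at most $i$,
$g_i(x)=0$ for $i>\phi(x)$, and $g(x)=\sum_{i\le\phi(x)}g_i(x)$. Define
$g'_i$ in the same way. The polynomial
$\sum_{i+i'\le r}g_i(x)g'_{i'}(x')$ has degree at most $r$. If
$\phi(x)+\phi'(x')\le r$, it contains all terms with $i\le\phi(x)$ and
$i'\le\phi'(x')$, and its other terms vanish. It then equals $g(x)g'(x')$.
\end{IEEEproof}

We now describe the LPN code. Let $k$ be large and $q=k^{10}$. For
$A\in\F_2^{q\times k}$, let
\[
\code_A=\{AS:\ S\in\F_2^{k\times q}\}\subseteq\F_2^{q\times q}.
\]
We need a sparse description of this code of nearly linear size.

\begin{definition}[Realization]\label{def:real}
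Let $M$ be a binary matrix whose rows are divided into \emph{internal} rows
$\Mi$ and \emph{output} rows $\Mo$. It \emph{realizes} a linear code
$\code$ if $\Mi$ has full row rank and $\Mo(\ker\Mi)=\code$. Its
\emph{surplus} is its number of rows minus its number of columns.
\end{definition}

The following theorem is due to Coppersmith; see \cite{Wil14} for an
exposition and for its use over $\F_2$. The idea of applying it to encode
many LPN secrets at once is from Applebaum, Cash, Peikert and Sahai
\cite{ACPS09}.

\begin{theorem}[Rectangular Products -- \cite{Cop82}]\label{the:copp}
The product of a $q\times q^{0.1}$ matrix and a $q^{0.1}\times q$ matrix is
computed by an arithmetic circuit over $\F_2$ of size
$q^2(\log q)^{O(1)}$.
\end{theorem}

\begin{lemma}[$\code_A$ Has a Sparse Realization]\label{lem:sparse}
There is $K=q^2(\log q)^{O(1)}$, independent of $A$, such that $\code_A$ is
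realized by a matrix with at most $K$ rows, at most three ones per row, no
zero column, and surplus at least $q^2/2$.
\end{lemma}
\begin{IEEEproof}
Substitute $A$ into the circuit of Theorem~\ref{the:copp}. At each gate,
keep only the part of its polynomial that is homogeneous of degree one in
$S$. At a product gate this part is $c_1l_2+c_2l_1$, where $c_i\in\F_2$ and
$l_i$ are the constant and linear parts of the two factors. We obtain a
circuit for $S\mapsto AS$ in which each gate is the sum of at most two
earlier values.

Take one column for each of the $kq$ inputs and one for each gate. For each
gate take an internal row that expresses its defining equation. For each of
the $q^2$ outputs take an output row that selects its value. The internal
rows are unitriangular on the gate columns, and their kernel consists of
the computations of the circuit. So the matrix realizes $\code_A$, with
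surplus $q^2-kq$. Deleting zero columns preserves the realization and can
only increase the surplus.
\end{IEEEproof}

The next two lemmas place this matrix inside the Boolean cube. Let $\cQ_d$
be the hypergraph with vertex set $\{0,1\}^d\times\{1,2,3\}$. We call the
last coordinate the \emph{color}. The hyperedges are the \emph{pairs}
$\{(v,i),(v',i)\}$, where $v$ and $v'$ differ in one coordinate, and the
\emph{triples} $\{v\}\times\{1,2,3\}$. For a set $\cE$ of hyperedges and a
set $\cV$ of vertices, the \emph{incidence matrix} has rows $\cE$ and
columns $\cV$, with a one where the vertex lies in the hyperedge.

We use the rearrangeability of the Bene\v{s} network \cite{Ben65}. Any
permutation of tokens placed on $\{0,1\}^m$ can be carried out in $2m-1$
stages. Each stage has a designated coordinate, and any two tokens whose
positions differ only in that coordinate either stay or trade places. The
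stages can be found in time polynomial in $2^m$.

\begin{lemma}[Sparse Matrices Embed in $\cQ_d$]\label{lem:embed}
For $K\ge2$ there is $d$ with $K\le2^d=O(K\log^2K)$ such that the following
holds. Let $M$ have at most $K$ rows, at most three ones per row, and no
zero column. If $M$ realizes $\code$, then some incidence matrix $M'$ of
$\cQ_d$ realizes $\code$ with the same surplus.
\end{lemma}
\begin{IEEEproof}
Let $m=\lceil\log K\rceil+2$, $L=2m-1$ and $d=m+2\lceil\log 2m\rceil$.
Using Gray codes, embed the grid $\{0,\dots,L\}^2$ as a subgraph of the
cube on the last $d-m$ coordinates. We may then name a vertex by an
\emph{address} in $\{0,1\}^m$, a \emph{clock} in the grid, and a color.
Label the rows of $M$ by strings $a\in\{0,1\}^{m-2}$.

Create a token for each nonzero entry of $M$. Place the tokens at distinct
addresses along a Hamiltonian path of $\{0,1\}^m$, so that the tokens of
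each column are consecutive. Give the first, second and third token of row
$a$, where present, the destinations $a00$, $a01$ and $a10$. Extend this to
a permutation and route it in $L$ stages.

We turn the route of each token into a path in color $1$ that starts at
clock $(0,0)$. In stage $\tau$, a token at clock $(\tau-1,\tau-1)$ moves to
clock $(\tau,\tau-1)$ if the designated bit of its address is $0$, and to
clock $(\tau-1,\tau)$ otherwise. There it flips that bit if its route says
so. It then moves to clock $(\tau,\tau)$. These paths are vertex-disjoint.
At a diagonal clock the tokens have distinct addresses. Two tokens at the
same off-diagonal clock arrived with the same designated bit, so their
addresses differ in some other coordinate.

At clock $(L,L)$, extend the path that ends at address $a01$ as follows. It
changes to color $2$ through the triple at that address, and then moves to
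address $a00$. The path that ends at $a10$ does the same with color $3$.
Now the $i$th token of row $a$ ends at address $a00$ in color $i$. Finally,
at clock $(0,0)$, join consecutive tokens of the same column by pairs.

For each column $b$ of $M$ we have built a tree, with vertex set $\cV_b$,
and these sets are disjoint. Let $\cV$ be their union. Let $\cE$ consist of
the tree hyperedges and, for each row $a$, the triple $e_a$ at address
$a00$ and clock $(L,L)$. Each tree hyperedge meets $\cV$ in exactly two
vertices, because the third vertex of a triple at $a01$ or $a10$ is unused.
Also, $e_a$ meets $\cV_b$ in exactly $M_{ab}$ vertices.

Declare the tree rows internal, and let $e_a$ have the type of row $a$. The
tree rows are linearly independent. Their kernel consists of the vectors
that are constant on each $\cV_b$, and on this kernel the rows $e_a$ act as
$M$. Hence $M'$ realizes $\code$. There are $|\cV_b|-1$ tree rows for each
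$b$, so the surplus is unchanged.
\end{IEEEproof}

\begin{lemma}[Copies of $\cQ_d$ Pack Densely]\label{lem:pack}
Let $d$ be large, $j=8d+3$ and $\ell=4d+2$. There are
$\nu\ge2^{7d}/(36d^2)$ disjoint copies of $\cQ_d$ whose vertices are
distinct points of weight $\ell$ in $\{0,1\}^j$, and whose hyperedges are
distinct points of weight $\ell+1$, with the following property. A vertex
$z$ and a hyperedge $x$, from any two copies, satisfy $z\prec x$ if and
only if $z$ belongs to $x$.
\end{lemma}
\begin{IEEEproof}
The first three coordinates encode the color by a string of weight two.
Split the other $8d$ coordinates into $4d$ blocks of length two. Let $w_i$
be the weight of block $i$, and call the block \emph{single} if $w_i=1$. At
least $2^{8d}/(8d+1)$ strings have $\sum_iw_i=4d$. By Hoeffding's
inequality, at most $e^{-d/2}2^{8d}$ strings have fewer than $d$ single
blocks. So at least $2^{8d}/(9d)$ strings have weight $4d$ and at least $d$
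single blocks. Among them keep those with the most frequent value of the
checksum $\sum_iiw_i\bmod4d$. At least $2^{8d}/(36d^2)$ strings remain.

All these conditions depend only on $(w_1,\dots,w_{4d})$. The remaining
strings therefore split into $d$-dimensional cubes, in which the first $d$
single blocks range over $\{01,10\}$ and everything else is fixed. Each
cube, with the three colors, gives the vertices of one copy. Represent a
hyperedge by the coordinatewise OR of its vertices.

A triple has $111$ in its color coordinates. To reach a vertex we must
delete one of these three ones, and this gives its own three vertices. A
pair has $11$ in some block $i$ that is single in its copy. Deleting a one
from block $i$ gives its own two vertices. Deleting a color coordinate does
not give a vertex. Deleting a one from a block $i'\ne i$ gives a string
whose checksum is off by $i-i'\not\equiv0\pmod{4d}$, so this is not a
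vertex either. This proves the stated property, which in turn shows that
distinct hyperedges are distinct points.
\end{IEEEproof}

We can now lower the mean height of one group of variables.

\begin{lemma}[$\code_A$ Lowers the Mean Height]\label{lem:base}
There is an absolute constant $B$ such that, for every large $k$, there is
$j=O(\log k)$ with the following property. For every
$A\in\F_2^{q\times k}$ there are
\begin{itemize}
\item a height $\phi_A:\{0,1\}^j\to\{0,\dots,j\}$ whose mean over the cube
is at most $j/2-j^{-B}$,
\item a set $O\subseteq\{0,1\}^j$, identified with the entries of $\nu$
matrices of size $q\times q$, and
\item a linear map $\Psi:\F_2^{O^c}\to\F_2^O$,
\end{itemize}
such that a function $g$ is $\phi_A$-adapted whenever
\begin{equation}\label{eq:checks}
g|_O+\Psi(g|_{O^c})\in(\code_A)^\nu.
\end{equation}
These objects are computed from $A$ by a circuit of size $2^{O(j)}$.
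\end{lemma}
\begin{IEEEproof}
Lemmas~\ref{lem:sparse} and~\ref{lem:embed} give an incidence matrix $M'$
of $\cQ_d$ that realizes $\code_A$ with surplus at least $q^2/2$. Here $d$
depends only on $k$, and $q^2\le2^d\le q^2(\log q)^{O(1)}$. Place $M'$ in
each of the $\nu$ copies from Lemma~\ref{lem:pack}. Let $\cV$ and $\cE$ now
denote the points of $\{0,1\}^j$ that correspond to all the columns and all
the rows. Let $O\subseteq\cE$ correspond to the output rows. Define
\[
\phi_A(x)=
\begin{cases}
\ell+1, & x\in\cV,\\
\ell, & x\in\cE,\\
|x|, & \text{otherwise.}
\end{cases}
\]
The points of $\cV$ have moved up by one, and those of $\cE$ down by one.
So the mean height is smaller than $j/2$ by
\[
\frac{|\cE|-|\cV|}{2^j}\ge\frac{\nu q^2}{2^{j+1}}
\ge\frac{q^2}{576\,d^2\,2^d}\ge j^{-B},
\]
for a suitable constant $B$.

For $i\ne\ell$, the set $\{\phi_A\le i\}$ is the Hamming ball of radius
$i$, on which every function is interpolated at degree $i$. The remaining
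set is $\{\phi_A\le\ell\}=U\cup\cE$, where
$U=\{x:|x|\le\ell\}\setminus\cV$. Let $P_0$ be the combination of the
$\chi_z$, $z\in U$, that agrees with $g$ on $U$. Consider the polynomials
\[
P=P_0+\sum_{z\in\cV}\xi_z\chi_z,
\]
which have degree at most $\ell$. For $z\in\cV$ the monomial $\chi_z$
vanishes on $U$, so $P=g$ on $U$. By Lemma~\ref{lem:pack}, on the rows of
each copy we have $P=P_0+M'\xi$, where $\xi$ is restricted to the columns
of that copy.

Work in one copy. Using a fixed right inverse of $\Mi'$, choose $\xi^0$ so
that $\Mi'\xi^0=g+P_0$ on the internal rows. Define $\Psi(g|_{O^c})$ to be
$P_0+\Mo'\xi^0$ on the output rows. This depends only on $g|_{O^c}$, and it
is linear. If \eqref{eq:checks} holds, there is $\xi^1\in\ker\Mi'$ with
$\Mo'\xi^1=g+\Psi(g|_{O^c})$ on the output rows. Taking $\xi=\xi^0+\xi^1$
in every copy makes $P=g$ on $\cE$. Hence $g$ is adapted.

Given the circuit of Theorem~\ref{the:copp}, every step takes time
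polynomial in $2^j$.
\end{IEEEproof}

It remains to combine many groups. Fix $A$, write $\Gamma=\{0,1\}^j$, and
give $\Gamma^\tau$ the height $\phi_A(x_1)+\dots+\phi_A(x_\tau)$.

\begin{definition}[Tables]\label{def:table}
A \emph{$(\tau,\lambda,\epsilon)$-table} is a random pair $(f,g)$ of maps
$\Gamma^\tau\to\F_2^{2^\lambda}$ such that every coordinate of $g$ is
adapted and $\prob(f(x)\ne g(x))\le\epsilon$ for every $x$.
\end{definition}

Lemma~\ref{lem:base} gives a $(1,0,k^{-\delta})$-table, which we call a
\emph{base table}. Choose $u\in\F_2^{O^c}$ and
$S_1,\dots,S_\nu\in\F_2^{k\times q}$ uniformly. Let
$E_1,\dots,E_\nu\in\F_2^{q\times q}$ have i.i.d.\ Bernoulli$(k^{-\delta})$
entries. Set
\begin{equation}\label{eq:base}
f|_{O^c}=u,\qquad f|_O=(AS_i+E_i)_{i\le\nu}+\Psi(u),
\end{equation}
and define $g$ in the same way with all $E_i=0$.

Larger tables are built from noisy matrix products. This follows the
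synthesizer construction of Naor and Reingold \cite{NaR99} and its noisy
form due to Banerjee, Peikert and Rosen \cite{BPR12}; see
\cite{YuS16,DJK26} for related constructions from LPN. We let the
dimensions shrink along the product, so that each noise vector is usually
zero.

Let $T$ be a positive integer, $\delta=1-1/(4T)$, and $\lambda$ a multiple
of $T$. Put $k_i=2^{\lambda(2-i/T)}$ for $0\le i\le T$. Take $T$
independent $(\tau,4\lambda,\epsilon)$-tables $(f_i,g_i)$, and read the
first $k_ik_{i-1}$ coordinates of $f_i$ and $g_i$ as $k_i\times k_{i-1}$
matrices. Let $v_0\in\F_2^{k_0}$ be uniform. For
$x_1,\dots,x_T\in\Gamma^\tau$ and $x_{\le i}=(x_1,\dots,x_i)$, define
\begin{equation}\label{eq:chain}
v_i(x_{\le i})=f_i(x_i)\,v_{i-1}(x_{\le i-1})+e_i(x_{\le i}),
\end{equation}
where all entries of $e_i$ are independent Bernoulli$(k_{i-1}^{-\delta})$.
The \emph{chain} of these tables is the pair $(f,g)$ with $f=v_T$ and
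$g(x_{\le T})=g_T(x_T)\cdots g_1(x_1)v_0$.

\begin{lemma}[Chains Are Tables]\label{lem:chain}
The chain is a $(T\tau,\lambda,T\epsilon+T2^{-\lambda/(2T)})$-table.
\end{lemma}
\begin{IEEEproof}
Its values have length $k_T=2^\lambda$. Each coordinate of $g$ is a sum of
products that contain one coordinate of each $g_i(x_i)$, so it is adapted
by Lemma~\ref{lem:add}. We have $f=g$ at a given point unless
$f_i(x_i)\ne g_i(x_i)$ or $e_i(x_{\le i})\ne0$ for some $i$. The first
event has probability at most $\epsilon$. Since $k_{i-1}\le2^{2\lambda}$,
the second has probability at most
\[
k_ik_{i-1}^{-\delta}=2^{-\lambda/T}k_{i-1}^{1/(4T)}\le2^{-\lambda/(2T)}.
\]
A union bound completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{the:prf}]
We may assume $\gamma\le1/4$. Fix the constants
\[
\alpha=\frac{\gamma}{2B+4},\qquad T=\lceil4^{1/\alpha}\rceil,\qquad
\delta=1-\frac1{4T}.
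\]
Throughout, $n$ is large. Let $D$ be the largest integer with
$T^D\le n^{1-3\alpha}$, and let $t=T^D$. Then $t>n^{1-3\alpha}/T$ and
$4^D\le t^\alpha\le n^\alpha$. Put
\[
\lambda_i=4^{D-i}\,T\lceil n^\alpha\rceil\quad(0\le i\le D),\qquad
k=2^{2\lambda_0}.
\]
The group size of Lemma~\ref{lem:base} is $j=O(n^{2\alpha})$. Hence
$tj=O(n^{1-\alpha})$, and in particular $tj\le n/2$.

\emph{Construction.} Choose one uniform matrix $A\in\F_2^{q\times k}$. From
now on, independence is conditional on $A$. A table of level $0$ consists
of $2^{\lambda_0}$ independent base tables. It is a
$(1,\lambda_0,\epsilon_0)$-table with
\[
\epsilon_0=2^{\lambda_0}k^{-\delta}\le2^{-\lambda_0/2}\le2^{-n^\alpha/2}.
\]
A table of level $i\ge1$ is the chain of $T$ independent tables of level
$i-1$, with $\lambda=\lambda_i$. By Lemma~\ref{lem:chain} and induction, it
is a $(T^i,\lambda_i,\epsilon_i)$-table with
$\epsilon_i\le(i+1)T^i2^{-n^\alpha/2}$. Thus
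$\epsilon_D\le2^{-n^\alpha/3}$.

For each $y\in\{0,1\}^{n-tj}$ take an independent table $(f_y,g_y)$ of
level $D$. For $x\in\Gamma^t$, let $F(x,y)$ and $G(x,y)$ be the first
coordinates of $f_y(x)$ and $g_y(x)$.

\emph{Distance.} Fix $A$. The indicator of each value of $y$ is adapted to
$|y|$. So by Lemma~\ref{lem:add}, $G$ is adapted to
\[
\phi(x,y)=\phi_A(x_1)+\dots+\phi_A(x_t)+|y|.
\]
It therefore agrees with a polynomial of degree at most
$r=\lfloor n/2-n^{1-\gamma}\rfloor$ wherever $\phi\le r$. The mean of
$\phi$ is at most $n/2-tj^{-B}$, and
\[
tj^{-B}=\Omega\big(n^{1-(2B+3)\alpha}\big)\ge3n^{1-\gamma}.
\]
At a uniform point, $\phi$ is a sum of independent terms whose squared
ranges add up to at most $tj^2+n=O(n^{1+\alpha})$. By Hoeffding's
inequality, the fraction of points with $\phi>r$ is at most
\[
\exp\big(-\Omega(n^{1-2\gamma-\alpha})\big)\le2^{-n^\alpha}.
\]

For each $y$, consider the fraction of $x$ with $F(x,y)\ne G(x,y)$. These
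are at least $2^{n/2}$ independent variables in $[0,1]$, each with mean at
most $2^{-n^\alpha/3}$. By Hoeffding's inequality again, their average is
at most $2\cdot2^{-n^\alpha/3}$, except with probability $\exp(-2^{n/3})$.
Outside this exceptional event, $F$ is within distance $2^{-n^c}N$ of
RM$(n,r)$, where $c=\alpha/2$. On the exceptional event we redefine $F$ to
be $0$. This changes its law by at most $\exp(-2^{n/3})$, so it suffices to
show that the original $F$ is pseudorandom.

\emph{Pseudorandomness.} We transform $F$ into a uniform word by a sequence
of replacements. Only the maps $f$ are involved.

First replace the columns of all the matrices $AS_i+E_i$ in
\eqref{eq:base}, one at a time, by fresh uniform vectors. Each replacement
is an instance of LPN with matrix $A$. Afterwards the maps $f$ of all base
tables are uniform and independent, also of $A$.

Then treat the chains in order of increasing level. When we reach a chain,
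its inputs $f_1,\dots,f_T$ are uniform, independent, and used nowhere else.
The vector $v_0$ is uniform. Suppose that $v_{i-1}$ has already been
replaced by a fresh uniform map. Stack the matrices $f_i(x_i)$, over all
$x_i$, into one uniform matrix with $k_{i-1}$ columns. For each prefix
$x_{\le i-1}$, the values \eqref{eq:chain} form an instance of LPN with
this matrix and with the secret $v_{i-1}(x_{\le i-1})$. This secret is used
nowhere else. Replace these instances by fresh uniform vectors, one prefix
at a time. Then $v_i$ is a fresh uniform map, and after $T$ rounds so is
the output of the chain. When all chains have been treated, $F$ is uniform.

All the tables together have $2^{n+o(n)}$ entries. So there are $2^{O(n)}$
replacements, and each LPN instance has $2^{O(n)}$ rows. Given the instance
for one replacement, the rest of the experiment is computed by a circuit of
size $2^{O(n)}$. Every instance has some dimension $k'\ge2^{n^\alpha}$ and
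noise rate $(k')^{-\delta}$.

Suppose that, for infinitely many $n$, a circuit of size $2^{n^\beta}$
distinguishes $F$ from uniform with advantage $2^{-n^\beta}$. Then one of
these instances is distinguished by a circuit of size
$2^{n^\beta}+2^{O(n)}$ with advantage $2^{-n^\beta-O(n)}$. Since
$n\le(\log k')^{1/\alpha}$, this contradicts LPN$(\delta)$.
\end{IEEEproof}

The positive part of Theorem~\ref{the:main} uses the following result.

\begin{theorem}[Capacity -- \cite{ReP24}]\label{the:rp}
On a BMS channel, a sequence of RM codes of increasing length whose rates
converge to a value below capacity has vanishing bit error probability
under bit-MAP decoding.
\end{theorem}

\begin{IEEEproof}[Proof of Theorem~\ref{the:main}]
Since $0<R<1$, we have $r_n=n/2+O(\sqrt n)$. Let $F$ be given by
Theorem~\ref{the:prf} with $\gamma=1/4$. Let $P$ be a codeword of
RM$(n,r_n)$ nearest to $F$, and put $Z=F+P$. For large $n$ we have
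$|Z|\le\eta N$, where $\eta=2^{-n^c}$. (For the finitely many other $n$,
put $Z=0$.) The channel input is
\[
V=X+Z=(X+P)+F,
\]
and $X+P$ is a uniform codeword independent of $F$. Hence $V$ is
pseudorandom.

For (ii), consider the following test on a word $v$. Send $v$ through $W$,
run the decoder, choose a uniform position $i$, and accept if the decoded
bit differs from $v_i$. If $v$ is uniform, only the $i$th channel output
carries information about $v_i$, so the test accepts with probability at
least $p_W$. If $v=V$, it accepts with probability at most $\eta$ plus the
bit error probability of the decoder. The two acceptance probabilities
differ by $o(1)$, which gives (ii).

For (iii), let the test accept if the decoded codeword is within distance
$(\rho+\eta)N$ of $v$. A uniform $v$ is that close to the code with
probability at most $2^{(R+h_2(\rho)-1+o(1))N}=o(1)$. For $v=V$, the test
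accepts whenever the decoded codeword is within distance $\rho N$ of $X$.
This gives (iii).

For (i), we use an area argument. Let $Y^\circ$ be the output of $W$ on
input $X$, with noise independent of $Z$. We may take the actual output to
be $Y_i=\sigma^{Z_i}(Y_i^\circ)$. By Fano's inequality and concavity,
\[
\Delta:=\sum_iH(Y_i^\circ\mid Y_i)
\le N\big(h_2(\eta)+\eta\log|\mathcal Y|\big)=o(N).
\]
Let the random set $J$ contain each position independently with probability
$\theta$, and let $\mathcal I(\theta)=\mathbb E_J\,I(X;Y_J)$.
Differentiation and the chain rule give
\[
\mathcal I'(\theta)=\sum_i\mathbb E_J\,I(X;Y_i\mid Y_{J\setminus i}).
\]
The information that $W$ conveys about a Bernoulli$(\pi)$ input is concave
in $\pi$, vanishes at $0$ and $1$, and equals $C$ at $1/2$. It is therefore
at least $2C\min\{\pi,1-\pi\}$. Given $Y_{J\setminus i}$, the variable
$Y_i^\circ$ is still the output of $W$ on $X_i$. Let $p_i$ be the error
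probability of the MAP estimate of $X_i$ from all of $Y$. Then
\begin{align*}
I(X;Y_i\mid Y_{J\setminus i})
&\ge I(X_i;Y_i^\circ\mid Y_{J\setminus i})-H(Y_i^\circ\mid Y_i)\\
&\ge2Cp_i-H(Y_i^\circ\mid Y_i).
\end{align*}
Choose $\theta_0<1$ with $\theta_0C>R$ and integrate over $[\theta_0,1]$.
With $J$ drawn at density $\theta_0$, we obtain
\begin{align*}
2C(1-\theta_0)\sum_ip_i&\le\mathbb E_J\,H(X\mid Y_J)+\Delta\\
&\le\mathbb E_J\,H(X\mid Y^\circ_J)+2\Delta.
\end{align*}
Observing $Y_J^\circ$ amounts to following $W$ by erasures, which is a BMS
channel of capacity $\theta_0C>R$. By Theorem~\ref{the:rp} and Fano's
inequality, $\mathbb E_J\,H(X\mid Y_J^\circ)=o(N)$. Hence
$\sum_ip_i=o(N)$.
\end{IEEEproof}

%----------------------------------------------------
\section{Generalizations and Discussion} \label{sec:general}
%----------------------------------------------------

The obstacle is specific to RM codes. Forney's concatenated codes
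\cite{For66} approach capacity with polynomial-time decoding, and their
outer code absorbs $o(N)$ arbitrary flips. For RM codes the obstacle is
present even on the noiseless channel. By part (iii) of
Theorem~\ref{the:main}, no efficient algorithm approximates the nearest
codeword to within a factor $o(2^{n^c})$.

Theorem~\ref{the:prf} is also a barrier to natural proofs in the sense of
Razborov and Rudich \cite{RaR97}. For $\gamma<1/2$, almost all functions
are at distance $(1/2-o(1))N$ from the polynomials of degree
$n/2-n^{1-\gamma}$. Yet no efficient test accepts a $1/\mathrm{poly}(N)$
fraction of all functions while rejecting every function within distance
$2^{-n^c}N$ of such a polynomial. The method of Razborov and Smolensky
\cite{Raz87,Smo87} does give tests of this kind for degree $O(\sqrt n)$. We
do not know where the transition lies. It would also be good to weaken the
assumption: our constant $\delta$ is close to $1$, because the chain in
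Lemma~\ref{lem:chain} must be long.

The main open problem is the BSC with $Z=0$. Our word $Z$ is far from
i.i.d., since its ones cluster on the points of large height and on
subcubes. This can matter. On the BEC, Gaussian elimination decodes in
polynomial time when $Z=0$, although Theorem~\ref{the:main} applies to that
channel as well. What we have shown is that, under low-noise LPN, an
efficient decoder for constant-rate RM codes on the BSC would have to be
just as brittle. It would lose all of its gain when a suitable vanishing
fraction of the bits is flipped. Whether such a decoder exists is unknown.

\end{document}
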